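\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\DelayP}{\mathsf{DelayP}}
\newcommand{\IncP}{\mathsf{IncP}}
\newcommand{\Enum}{\textnormal{\textsc{Enum}}}
\newcommand{\CSAT}{\textnormal{\textsc{CircuitSat}}}
\newcommand{\Dead}{\mathrm{Dead}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\gate}{\mathrm{gate}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\blue}{\mathrm{blue}}
\newcommand{\closed}{\mathrm{closed}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openproblem}{Open problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Polynomial delay enumeration of constraint satisfaction problems\\
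has no effective classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we study the problem of listing all solutions of a constraint
satisfaction problem over a fixed language. For boolean languages, Creignou and
H\'ebrard determined in 1997 when this can be done with polynomial delay, and the
extension of their classification to larger domains has remained open. We prove
that no effective extension exists: there is a finite domain over which it is
undecidable whether a language admits a polynomial delay algorithm. Such a
statement needs a hypothesis, since every language admits one if
$\mathsf{P}=\mathsf{NP}$. Ours is that the satisfiability of boolean circuits
takes time exponential in the number of inputs. We build languages whose solution
sets are the product of a closure, which is cheap to list, and of a set listed by
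an expensive backtrack search. Whether the delay is polynomial depends on the ratio
between two dimensions, and we reduce to this ratio the approximation of the sofic
value of a subgroup test. We also show that these enumeration problems form a
strict hierarchy with respect to incremental time.
\end{abstract}

\section{Introduction}

To enumerate a set is to output each of its elements exactly once. The sets of
interest are often exponentially larger than their description, so the total
running time says little about an algorithm. One rather bounds its \emph{delay},
the time spent between two outputs, and regards a problem as tractable when the
delay is polynomial in the input~\cite{JYP}. A weaker guarantee is
\emph{incremental polynomial time}: producing $k$ solutions takes a time
polynomial in $k$ and in the input.

Constraint satisfaction problems (CSP) are a natural testing ground for these
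notions. A \emph{language} $\Gamma$ is a finite set of relations over a finite
domain, and $\Enum(\Gamma)$ is the problem of listing the solutions of a
conjunction of constraints taken from $\Gamma$. Over the boolean domain, Creignou
and H\'ebrard~\cite{CH} proved that the delay can be made polynomial when $\Gamma$
is Horn, anti-Horn, bijunctive or affine, and in no other case unless
$\mathsf{P}=\mathsf{NP}$. Cohen~\cite{Cohen} carried their algorithm over to every
domain. It applies when the decision problem stays in $\mathsf{P}$ after the
constants are added to $\Gamma$, a condition which the dichotomy theorem of
Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk} characterizes. Schnoor and
Schnoor~\cite{SS} found that on larger domains this condition is not necessary, and
they gave new algorithms and hardness results as a first step towards a dichotomy.
A complete classification has been missing since then,
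see~\cite[Section~7.3.1]{Strozecki}.

In this article, we settle this classification problem in the negative. Our main
theorem states that over some fixed finite domain, \emph{no algorithm can decide,
given $\Gamma$, whether $\Enum(\Gamma)$ has a polynomial delay algorithm}. This
rules out any effective criterion, whether it is expressed with polymorphisms,
with partial polymorphisms or otherwise. The languages we use are easy in other
respects: all their instances have a constant solution, and their solutions can be
listed in incremental polynomial time.

If $\mathsf{P}=\mathsf{NP}$ then all languages have polynomial delay, so a
hypothesis is unavoidable. We assume that for some $c>0$, the satisfiability of
circuits with $N$ inputs and size $m$ cannot be decided in time $2^{cN}m^{O(1)}$.
If this failed, every polynomial time function could be inverted on $N$-bit
arguments in time $O(2^{\varepsilon N})$ for all $\varepsilon>0$. Our hypothesis
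follows from the exponential time hypothesis (ETH)~\cite{IP}, which is the same
assertion for $3$-CNF formulas, but we do not assume ETH. Indeed, recent
manuscripts claim subexponential algorithms for formulas of fixed width,
see~\cite{AfterETH}. We know of no such algorithm for general circuits, whose usual
translation into $3$-CNF adds one variable per gate.

We use two classical methods which also appear in the work of Mary and Strozecki~\cite{MS} on closures of sets
of vectors by coordinatewise operations. They obtain a polynomial delay from a
backtrack search, because the extension problem of a boolean closure is easy, and
they list the closures which are vector spaces directly by a Gray code. We combine
the two methods on the same instance. The solution sets of our languages are
products $H\times W$, where $W$ is a vector space of dimension $w$ and the
extension problem of $H$ is a circuit satisfiability problem with $u$ inputs. The
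time taken to list $W$ is spent on the backtrack search for $H$, and whether it
suffices depends on the supremum of $u/w$ over all instances. The idea that easy
solutions buy time for hard ones is not new. It appears in the work of Bulatov,
Dalmau, Grohe and Marx~\cite{BDGM} on structural restrictions of CSP, and Capelli
and Strozecki~\cite{CS} use it to separate classes of incremental time under ETH.

The main step is to show that the supremum of $u/w$ cannot be approximated.
Undecidable comparisons between numbers of solutions are known from database
theory~\cite{IR}, but there the instances are fixed and the relations vary, and we
need the opposite. We start from the theorem of Bowen, Chapman, Lubotzky and
Vidick on subgroup tests~\cite{BCLV,BCV}. Two obstacles have to be overcome. First,
a language cannot require its instances to be well formed, so we choose $u$ and $w$
in such a way that each flaw of an instance lowers their ratio. Second, the
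critical ratio depends on the exact exponent of circuit satisfiability, which is
unknown. We show that an effective classification would let us compute it.

The theorem on subgroup tests is the only deep result in this proof, and we cite
it from preprints. In a second part, we give a variant which relies instead on a
published theorem of Bridson and Wilton~\cite{BW}. It assumes that exhaustive
search is essentially optimal for circuits, and in return the domain is explicit
and the tractable languages are not even recursively enumerable.

\subsection{Organization of the paper}

In Section~\ref{sec:prelim}, we recall the complexity classes, the backtrack search
and subgroup tests. In Section~\ref{sec:pay}, we state the main theorem, define our
languages and locate the ratio at which their delay stops being polynomial. In
Section~\ref{sec:undec}, we turn tests into tiles (Section~\ref{sec:tiles}) and
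tiles into languages (Section~\ref{sec:count}), and we finish the proof
(Section~\ref{sec:proof}). Finally, Section~\ref{sec:explicit} contains the variant
over an explicit domain and discusses the limits of the method.

\section{Preliminary}\label{sec:prelim}

We write $[n]$ for $\{1,\dots,n\}$ and $\Z_n$ for the integers modulo $n$. An
\emph{instance} $I$ of $\Enum(\Gamma)$ is a finite set $V$ of variables together
with a list of relations of $\Gamma$ applied to tuples of variables, where
repetitions are allowed. Its size is $|I|$. When a language is itself the input of
an algorithm, it is given by the tuples of its relations.

\subsection{Complexity}

All algorithms are deterministic and run on a RAM with logarithmic cost. An
enumeration problem is in $\DelayP$ if it has an algorithm for which the time
before the first output, between two outputs and after the last output is
$|I|^{O(1)}$. For a real $a\geq1$, it is in $\IncP_a$ if it has an algorithm which,
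for every $k\geq 1$, has output $k$ solutions or has stopped after $k^a|I|^{O(1)}$
steps. We have $\DelayP\subseteq\IncP_1$, and $\IncP$ is the union of the classes
$\IncP_a$.

The \emph{extension problem} of a set $H\subseteq D^n$ asks whether a given vector
of length at most $n$ is a prefix of an element of $H$. The \emph{backtrack search}
explores these prefixes depth first. It visits $O(n)$ of them between two outputs,
which gives the following classical bound, see~\cite[Section~2.1]{MS}.

\begin{proposition}\label{prop:backtrack}
If the extension problem of $H\subseteq D^n$ can be solved in time $T\geq n$, then
$H$ can be enumerated with delay $T\cdot(n|D|)^{O(1)}$.
\end{proposition}

The problem $\CSAT$ asks whether a boolean circuit with $N$ inputs and size
$m\geq N$ is satisfiable. We let
\[
\sigma=\inf\{\,c>0 \mid \CSAT \text{ can be solved in time } 2^{cN}m^{O(1)}\,\},
\]
where the polynomial may depend on $c$. Exhaustive search works with $c=1$, hence
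$0\leq\sigma\leq1$. Our hypothesis is that $\sigma>0$.

\subsection{Subgroup tests}

Let $F(S)$ be the free group on a finite set $S$. By an \emph{action} we mean a
right action of $F(S)$ on a finite nonempty set $X$. It amounts to choosing a
permutation of $X$ for each element of $S$.

\begin{definition}
A \emph{test} is a triple $(S,K,\cG)$, where $K$ is a finite nonempty subset of
$F(S)$ and $\cG$ is a family of subsets of $K$. A point $x$ of an action is
\emph{good} if $\{f\in K\mid x\cdot f=x\}$ belongs to $\cG$, and \emph{bad}
otherwise. The \emph{error} of the test is the infimum, over all actions, of the
proportion of bad points.
\end{definition}

\begin{theorem}[adapted from~\cite{BCLV,BCV}]\label{thm:AL}
There is an algorithm which maps a Turing machine $M$ to a test and a rational
$\lambda\in(0,1]$, such that the error of the test is $0$ if $M$ halts and is at
least $\lambda$ otherwise.
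\end{theorem}

This is the main theorem of~\cite{BCV}, which maps $M$ to a non-local game,
composed with the translation of such games into subgroup tests of~\cite{BCLV}. In
these papers, a subgroup test is a probability distribution over finitely many
\emph{challenges} of the above form. Its \emph{sofic value} is the supremum, over
all actions, of the probability that a random point passes a random challenge. The
value is $1$ when $M$ halts and at most $1-\lambda$ otherwise. Our formulation
follows by calling a point good when it passes every challenge of positive
probability.

\section{Closures which pay for a backtrack search}\label{sec:pay}

This section and the next are devoted to the proof of our main theorem.

\begin{theorem}\label{thm:main}
Assume that $\sigma>0$. There is a finite domain $D$ such that the set of languages
$\Gamma$ over $D$ with $\Enum(\Gamma)\in\DelayP$ is undecidable. For every real
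$a\geq1$, the same holds for $\IncP_a$, over a domain which depends on $a$. Both
statements remain true under the promise that $\Enum(\Gamma)\in\IncP$ and that
every instance has a constant solution.
\end{theorem}

\subsection{Schemes}

In our languages, the value of a variable $x$ is made of several bits $x(p)$, which
we call its ports. Most constraints only state equalities between ports.

\begin{definition}
A \emph{scheme} $\Sigma$ consists of two disjoint finite sets $P$ and $Q$, the
\emph{search ports} and the \emph{padding ports}, and of a finite set of
\emph{shapes}. A shape of arity $r$ is a set of equations of the form $x_i(p)=0$ or
$x_i(p)=x_j(p')$, with $i,j\in[r]$ and with $p,p'$ both in $P$ or both in $Q$.
Every scheme contains the unary shape $\Dead$, which sets all ports to $0$. A
\emph{system} over $\Sigma$ is a finite set $V$ of variables together with a list
of shapes applied to tuples of variables, with repetitions allowed.
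\end{definition}

The equations of a system $I$ define two vector spaces
$U(I)\subseteq\{0,1\}^{V\times P}$ and $W(I)\subseteq\{0,1\}^{V\times Q}$, whose
dimensions are denoted by $u(I)$ and $w(I)$. The equalities split $V\times P$ and
$V\times Q$ into classes, and a class is \emph{free} if none of its elements is set
to $0$. The characteristic vectors of the free classes form bases of $U(I)$ and
$W(I)$. In particular, $W(I)$ is a closure under addition, and a Gray code lists it
with polynomial delay as in~\cite[Section~3.2]{MS}. The \emph{ratio} $\rho(\Sigma)$
is the least $\rho\geq0$ such that $u(I)\leq\rho\,w(I)$ for all systems $I$. It
exists for all schemes to which we apply this notion.

We associate with $\Sigma$ a language $\Gamma(\Sigma)$ over the domain
\[
D=D_1\times\{0,1\}^Q,\qquad\text{where}\quad
D_1=\{\off\}\cup\{0,1\}^{P\cup\{\gate\}}
\]
and $\gate$ is a new port. A tuple of elements of $D_1$ satisfies the
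\emph{switched} version of a condition if all its entries are $\off$, or if none is
$\off$ and the condition holds. Each shape gives a relation of $\Gamma(\Sigma)$:
the first components satisfy the switched version of its equations on $P$, and the
second components satisfy its equations on $Q$. The remaining relations, called
\emph{circuit relations}, leave the second components unconstrained. Their first
components satisfy the switched version of one of the following conditions, where
$p\in P$ and $\beta\in\{0,1\}$:
\[
\begin{array}{ll}
\mathrm{Link}(x,y) & \text{no condition},\\
\mathrm{In}_{p,\beta}(x,y) & x(p)=\beta\ \Rightarrow\ y(\gate)=1,\\
\mathrm{And}(x,y,z) & x(\gate)=y(\gate)=1\ \Rightarrow\ z(\gate)=1,\\
\mathrm{False}(x) & x(\gate)=0.
\end{array}
\]

An instance $I$ of $\Enum(\Gamma(\Sigma))$ becomes a system when its circuit
constraints are forgotten, which defines $u(I)$, $w(I)$ and $W(I)$. No constraint
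relates the two components, so the set of solutions is a product $H(I)\times W(I)$
with $H(I)\subseteq D_1^V$. The vector $h_0$ which is $\off$ everywhere belongs to
$H(I)$. Hence every instance has the constant solution $(h_0,0)$.

\subsection{The threshold}

We first show how the listing of $W(I)$ hides the cost of the search for $H(I)$.

\begin{proposition}\label{prop:upper}
Let $a\geq1$. Assume that $\CSAT$ can be solved in time $2^{cN}m^{O(1)}$ and that
$c\,u(I)\leq a\,w(I)$ for every system $I$ over $\Sigma$. Then
$\Enum(\Gamma(\Sigma))$ is in $\IncP_a$. If $a=1$, it is in $\DelayP$.
\end{proposition}

\begin{proof}
Let $I$ be an instance, $u=u(I)$ and $w=w(I)$. We start with the extension problem
of $H(I)$. Say that two variables are adjacent when they occur in a common
constraint. In an element of $H(I)$, a connected component is either entirely
$\off$ or nowhere $\off$, and the first choice always satisfies its constraints.
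Let $V_1$ be the union of the components in which the given prefix prescribes some
value other than $\off$. If it also prescribes $\off$ in $V_1$, there is no
extension. Otherwise we set the variables outside $V_1$ to $\off$, and it remains
to choose the ports of $V_1$.

Once the search ports are chosen, the conditions on the gate ports of $V_1$,
prescribed values included, form a Horn formula. Since Horn satisfiability is in
$\mathsf{P}$, we can build in polynomial time a circuit which reads one bit for
each free class of $V\times P$, checks the prescribed search ports and decides this
formula. The circuit has $u$ inputs, and it is satisfiable exactly when the
extension exists. The extension problem is therefore solved in time
$2^{cu}|I|^{O(1)}\leq2^{aw}|I|^{O(1)}$. By Proposition~\ref{prop:backtrack}, there
is a polynomial $\pi$ such that the backtrack search lists
$H(I)\setminus\{h_0\}$ with delay $2^{aw}\pi(|I|)$.

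We output the blocks $\{h\}\times W(I)$ one after the other, beginning with
$h=h_0$, which requires no search. Each block has $2^w$ elements and is listed with
polynomial delay. If $k\leq2^w$, the first $k$ solutions take time $k|I|^{O(1)}$.
If $k>2^w$, we wait for the search at most $k/2^w$ times before we have output $k$
solutions or stopped. This takes time
$k\,2^{(a-1)w}|I|^{O(1)}\leq k^a|I|^{O(1)}$.

When $a=1$, we run the search in the background. After each output we advance it by
$\pi(|I|)$ steps, and we pause it as soon as it has found its next element. By the
end of a block it has found this element or has stopped, so the delay is
polynomial.
\end{proof}

Conversely, one system with a large ratio is enough to turn an enumeration
algorithm into an algorithm for $\CSAT$.

\begin{proposition}\label{prop:lower}
Assume that $\Enum(\Gamma(\Sigma))\in\IncP_a$, and let $I_0$ be a system with
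$u(I_0)>0$. Then $\CSAT$ can be solved in time $2^{cN}m^{O(1)}$ for
$c=a\,w(I_0)/u(I_0)$.
\end{proposition}

\begin{proof}
Consider a circuit with $N$ inputs. By De Morgan's laws, its negation is computed
by a circuit of size $O(m)$ with binary gates $\wedge$ and $\vee$ and with literals
at the leaves. Take $t=\lceil N/u(I_0)\rceil$ disjoint copies of $I_0$. They have
at least $N$ free classes of search ports, so we can represent the inputs by ports
$x_1(p_1),\dots,x_N(p_N)$ taken from distinct free classes.

For each node $v$ of the negated circuit, we add a variable $y_v$ with the
constraint $\Dead(y_v)$. If $v$ is the literal stating that input $i$ has value
$\beta$, we add $\mathrm{In}_{p_i,\beta}(x_i,y_v)$. If $v=v_1\wedge v_2$, we add
$\mathrm{And}(y_{v_1},y_{v_2},y_v)$. If $v=v_1\vee v_2$, we add
$\mathrm{And}(y_{v_j},y_{v_j},y_v)$ for $j=1,2$. We add $\mathrm{False}(y_v)$ for
the output node, and we make the instance connected with $\mathrm{Link}$
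constraints. The resulting instance $I$ has polynomial size. The new variables have
no free port, so $w(I)=t\,w(I_0)$.

An element of $H(I)$ other than $h_0$ is nowhere $\off$, and by induction it has
$y_v(\gate)=1$ at every node $v$ which is true on the represented input. Hence the
output of the negated circuit is false, and this input satisfies the original
circuit. Conversely, a satisfying input extends to a vector of $U(I)$, and we
obtain an element of $H(I)$ by setting $y_v(\gate)$ to the value of $v$ and the
other gate ports to $0$. The circuit is thus satisfiable if and only if $I$ has
more than $2^{t\,w(I_0)}$ solutions. The enumeration algorithm decides this in time
$(2^{t\,w(I_0)}+1)^a|I|^{O(1)}=2^{cN}m^{O(1)}$.
\end{proof}

\begin{corollary}\label{cor:threshold}
Let $a\geq1$. If $\sigma\rho(\Sigma)<a$, then $\Enum(\Gamma(\Sigma))$ is in
$\IncP_a$, and in $\DelayP$ when $a=1$. If $\sigma\rho(\Sigma)>a$, then it is not
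in $\IncP_a$.
\end{corollary}

\begin{proof}
In the first case, apply Proposition~\ref{prop:upper} to some $c>\sigma$ with
$c\rho(\Sigma)\leq a$. In the second case, some system satisfies
$\sigma\,u(I_0)>a\,w(I_0)$, and Proposition~\ref{prop:lower} would solve $\CSAT$
with an exponent $c<\sigma$.
\end{proof}

In particular, $\Enum(\Gamma(\Sigma))$ is in $\IncP$ whenever the ratio exists.

\subsection{A hierarchy}

When $\Dead$ is the only shape, the ratio is $|P|/|Q|$. It can thus be any positive
rational, and Corollary~\ref{cor:threshold} places a hierarchy like that
of~\cite{CS} inside CSP.

\begin{corollary}
If $\sigma>0$, then for all $1\leq a<a'$ there is a language $\Gamma$ such that
$\Enum(\Gamma)\in\IncP_{a'}\setminus\IncP_a$.
\end{corollary}

For instance, $|P|=2$ and $|Q|=1$ give a language on $18$ elements. By
Propositions~\ref{prop:upper} and~\ref{prop:lower}, it has a polynomial delay
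algorithm if and only if $\CSAT$ can be solved in time $2^{N/2}m^{O(1)}$.

\section{Undecidability}\label{sec:undec}

We now build schemes whose ratio reflects the error of a test. To keep the domain
fixed, the sets of ports must not depend on the test. The test will only be
recorded in the shapes.

\subsection{Tiles}\label{sec:tiles}

We first replace the generators of a test by two permutations, and its conditions
by patterns which only require the presence of arcs and colours.

A \emph{board} is a finite nonempty set $Y$ with two permutations $A$ and $B$,
written on the right, in which each point is coloured red or blue. We view it as a
directed graph with arcs labelled $A$ and $B$. A \emph{tile} is a finite directed
graph with arcs labelled $A$ and $B$, vertices coloured red or blue, and a root. It
must be connected when directions are ignored, and its root must have an incoming
and an outgoing arc of each label. Given a set $\cT$ of tiles, a point $y$ of a
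board is \emph{covered} if there is a map from some tile of $\cT$ to the board, not
necessarily injective, which preserves labelled arcs and colours and sends the root
to $y$.

\begin{lemma}\label{lem:tiles}
From a test, one can compute a finite set $\cT$ of tiles and an integer
$\Delta\geq2$ such that:
\begin{enumerate}
\item if some action has a proportion $\zeta$ of bad points, then some board has a
proportion at most $\zeta$ of uncovered points;
\item if some board has a proportion $\zeta\leq1/2$ of uncovered points, then some
action has a proportion at most $\Delta\zeta$ of bad points.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the test be $(S,K,\cG)$, with $S=\{s_1,\dots,s_d\}$. Let $L$ be the largest
length of a word of $K$, and let $h=d+4|K|+5$. The group $F(S)$ acts on any board
by $y\cdot s_i=yA^iBA^{-i}$. We call $y$ a \emph{base point} if $y$ and $yA$ are
both red. We call $y$ \emph{valid} if the following two conditions hold.
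\begin{itemize}
\item[(V1)] One of $y,yA,\dots,yA^{h-1}$ is a base point.
\item[(V2)] If $y$ is a base point, then so are $y\cdot s_1,\dots,y\cdot s_d$, and
there is $G\in\cG$ with this property: $y\cdot f=y$ for every $f\in G$, and for
every $f\in K\setminus G$ there is $0\leq t<h$ such that $yA^t$ and
$(y\cdot f)A^t$ have different colours.
\end{itemize}
To check validity, one follows from $y$ words in $A^{\pm1},B^{\pm1}$ of length at
most $\ell=(L+1)(2d+1)+h$, reads colours and requires some endpoints to be equal.
Let $\cT$ consist, up to isomorphism, of the tiles with at most $5^\ell$ vertices
in which $A$ and $B$ are partial injections, every word of length at most $\ell$
can be followed from the root, and the root is valid. This set is computable. The
ball of radius $\ell$ around a valid point of a board is such a tile. Conversely, a
map from such a tile to a board preserves the endpoints of words, their colours and
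their equalities, so it sends the root to a valid point. Hence the covered points
are exactly the valid ones.

For the first item, consider an action on $X$. The graph which joins $x$ to
$x\cdot f$, whenever $f\in K$ and $x\cdot f\neq x$, has degree at most $2|K|$. It
therefore has a proper colouring $\chi:X\to[2|K|+1]$. On $Y=X\times\Z_h$, let
$(x,t)A=(x,t+1)$. Let $(x,t)B=(x\cdot s_t,t)$ if $1\leq t\leq d$, and let $B$ fix
the other points. We colour $(x,t)$ red exactly when $t\in\{0,1,2\chi(x)+1\}$.
Since $3\leq2\chi(x)+1\leq h-2$, the base points are the points $(x,0)$, and (V1)
holds everywhere. Moreover $(x,0)\cdot f=(x\cdot f,0)$ for all $f\in F(S)$. If $x$
is good, then $(x,0)$ satisfies (V2), with $t=2\chi(x)+1$ for every $f\in K$ which
moves $x$. So the only uncovered points are of the form $(x,0)$ with $x$ bad.

For the second item, let $Z$ be the set of uncovered points of a board $Y$, and let
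$X$ be its set of base points. By (V1) we have $|X|\geq|Y\setminus Z|/h\geq|Y|/(2h)$.
By (V2), the map $x\mapsto x\cdot s_i$ is an injection of $X\setminus Z$ into $X$.
We extend it to a permutation of $X$ for each $i$, which defines a new action $*$
on $X$.

Let $x\in X$ be such that $x*f'\notin Z$ for every prefix $f'$ of a word of $K$,
including the empty prefix and the word itself. Along a word of $K$, each step then
joins two points of $X\setminus Z$, so it is the same for both actions, whether the
letter is $s_i$ or $s_i^{-1}$. Hence $x*f=x\cdot f$ for all $f\in K$. As $x$
satisfies (V2), the set of $f\in K$ which fix $x$ is some $G\in\cG$, and $x$ is
good for $*$. There are at most $|K|(L+1)$ prefixes and each acts as a permutation
of $X$. So there are at most $|K|(L+1)|Z|$ bad points, and we can take
$\Delta=2h|K|(L+1)$.
\end{proof}

\subsection{Counting classes}\label{sec:count}

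We fix a finite set $\cT$ of tiles, an integer $b\geq36$ and a rational
$\gamma\in[0,1]$ with denominator $q$. The parameters $b$ and $\gamma$ serve to
bring the ratio close to the threshold. The first is a coarse setting, which
changes the ports. The second is a fine setting, which changes only the shapes.

An integer $t$ is \emph{open} if
$\lfloor(t+1)\gamma\rfloor-\lfloor t\gamma\rfloor=1$, and \emph{closed} otherwise.
This depends only on $t$ modulo $q$. Among $L$ consecutive integers, at most
$\gamma L+1$ are open, and exactly $\gamma L$ are open when $q$ divides $L$. For
$T\in\cT$ and $\varphi\in\Z_q$, we obtain the \emph{extended tile} $T_\varphi$ by
attaching to the root a directed cycle of length $q$, whose arcs are labelled $C$
and whose other vertices are new. The vertices of the cycle are numbered in order
by $\Z_q$, the root has number $\varphi$, and those with a closed number are
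declared closed.

The scheme $\Sigma(\cT,b,\gamma)$ has the following ports.
\begin{itemize}
\item The search ports are $9$ copies of each of $A^+$, $A^-$, $B^+$, $B^-$, $C^+$,
$C^-$, $\red$ and $\blue$, then $2$ copies of $\closed$, and $b-36$ plain ports.
\item The padding ports are $74$ copies of $\rt$ and $37$ plain ports.
\end{itemize}
Besides $\Dead$, there is one shape for each extended tile, with one argument $x_v$
for each vertex $v$. An arc from $v$ to $v'$ with label $X\in\{A,B,C\}$ gives the
equation $x_v(X^+)=x_{v'}(X^-)$. If $v$ is red, blue, closed or the root, then the
port of $x_v$ with that name is set to $0$. These equations are imposed on each
copy separately. Plain ports are constrained only by $\Dead$.

The shapes of a system $I$ draw labelled arcs between its variables, and they mark
some variables as red, blue, closed or root. A variable may get several marks, and
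several arcs with the same label. It is \emph{live} if $\Dead$ is not applied to
it. Let $n$ be the number of live variables and $z$ the number of live variables
which are not roots. Let $\nu_\red$, $\nu_\blue$ and $\nu_\closed$ count the live
variables which lack the corresponding mark. For a label $X$, let $\kappa_X$ be the
number of free classes formed by one copy of the ports $X^+$ and $X^-$. Then
\begin{equation}\label{eq:uw}
\begin{aligned}
u(I)&=9(\kappa_A+\kappa_B+\kappa_C+\nu_\red+\nu_\blue)+2\nu_\closed+(b-36)n,\\
w(I)&=37(n+2z).
\end{aligned}
\end{equation}

An $X$-arc from $x$ to $x'$ is \emph{clean} if $x(X^+)$ and $x'(X^-)$ form a free
class on their own. In other words, both ends are live, and the arc is the only
$X$-arc leaving $x$ and the only one entering $x'$. Arcs with the same ends and
label are identified. The clean $X$-arcs form a partial injection on the live
variables, and we denote their number by $n-e_X$. Let $e_0$ be the number of live
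variables which are both red and blue. The \emph{defect} of the system is
\[
\delta=z+e_0+e_A+e_B+e_C.
\]
The next lemma shows that every unit of defect lowers $u$ relative to $w$.

\begin{lemma}\label{lem:count}
Every system satisfies $u(I)\leq(b+2\gamma)(n+2z)-\delta$.
\end{lemma}

\begin{proof}
Fix a label $X$. Of the $2n$ ports $X^\pm$ of live variables, exactly $2e_X$ do not
belong to a clean arc. Let $\iota$ be the number of those which are alone in their
class. A root has an incoming and an outgoing $X$-arc, so $\iota\leq2z$. A free
class which is neither a single port nor a clean arc has at least three elements.
Hence
\[
\kappa_X\leq(n-e_X)+\iota+\frac{2e_X-\iota}{3}\leq n-\frac{e_X}{3}+\frac{4z}{3}.
\]
Every root has a colour, so at most $z$ live variables have none, and
\[
\nu_\red+\nu_\blue\leq n+z-e_0.
\]

We now bound $\nu_\closed$. The clean $C$-arcs split the live variables into $e_C$
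paths, possibly reduced to one variable, and some cycles. Those which contain no
root have at most $z$ variables in total. Let $\Pi$ be a path or a cycle with $L$
variables which contains a root $x$, coming from an extended tile $T_\varphi$. The
cycle of $T_\varphi$ gives a walk $(x_t)_{t\in\Z}$ along $C$-arcs such that $x_0=x$
and such that $x_t$ is closed whenever $\varphi+t$ is closed. As the arcs of $\Pi$
are clean, this walk follows $\Pi$ in both directions for as long as $\Pi$
continues. If $\Pi$ is a path, its variables are the $x_t$ for $L$ consecutive
values of $t$, so at most $\gamma L+1$ of them are not closed. If $\Pi$ is a cycle,
each of its variables occurs $q$ times among $x_0,\dots,x_{qL-1}$. A variable which
is not closed occurs only at the $\gamma qL$ indices for which $\varphi+t$ is open,
so there are at most $\gamma L$ such variables. Altogether,
\[
\nu_\closed\leq\gamma n+e_C+z.
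\]

Substituting these bounds in~\eqref{eq:uw} gives
\[
u(I)\leq(b+2\gamma)n-3e_A-3e_B-e_C-9e_0+47z,
\]
and the lemma follows since $2(b+2\gamma)\geq48$.
\end{proof}

A system of small defect is close to a well covered board. In the next statement,
$\tau$ is the largest number of vertices of a tile of $\cT$. Note that it does not
depend on $\gamma$.

\begin{lemma}\label{lem:repair}
If a system has $n\geq1$ live variables and defect $\delta$, then there is a board
with $n$ points of which at most $2\cdot5^\tau\delta$ are uncovered.
\end{lemma}

\begin{proof}
The points of the board are the live variables. We extend the clean $A$-arcs and
the clean $B$-arcs to two permutations. A point is red if it has the red mark, and
blue otherwise. Call a live variable \emph{spoiled} if it has both colour marks, or
if it lacks a clean incoming or a clean outgoing arc for one of the labels $A$ and
$B$. There are at most $e_0+2e_A+2e_B$ spoiled variables. All $A$-arcs and $B$-arcs
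at a live variable which is not spoiled are clean.

The undirected graph of the clean $A$-arcs and $B$-arcs has degree at most $4$.
Hence at most $5^\tau(e_0+2e_A+2e_B)$ variables lie at distance less than $\tau$
from a spoiled one in this graph. Let $x$ be any other live root, coming from an
extended tile $T_\varphi$. The tile $T$ is connected and has at most $\tau$
vertices. By induction on the distance to its root, its vertices are sent to live
variables which are not spoiled, and its arcs to clean arcs. This map preserves the
arcs and the colours of the board, so $x$ is covered. The number of uncovered
points is thus at most $z+5^\tau(e_0+2e_A+2e_B)\leq2\cdot5^\tau\delta$.
\end{proof}

In the other direction, a well covered board almost attains the bound of
Lemma~\ref{lem:count}.

\begin{lemma}\label{lem:complete}
If some board has a proportion $\zeta$ of uncovered points, then there is a system
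whose $n\geq1$ variables are all live, with $u(I)\geq(b+2\gamma)n$ and
$z\leq\zeta n$.
\end{lemma}

\begin{proof}
Let $Y$ be the board and let $V=Y\times\Z_q$. We let $A$ and $B$ act on the first
coordinate, and $C$ add $1$ to the second. The variable $(y,t)$ has the colour of
$y$, and it is closed when $t$ is closed. For every $t\in\Z_q$ and every point $y$
covered by a tile $T$, we apply the shape of $T_t$, sending $T$ into $Y\times\{t\}$
by the covering map and the cycle onto $\{y\}\times\Z_q$. Then $(y,t)$ is a root,
so $z\leq\zeta n$. The arcs and marks drawn by these shapes are among those we have
just defined on $V$. Therefore $\kappa_X\geq n$ for each label,
$\nu_\red+\nu_\blue\geq n$ and $\nu_\closed\geq\gamma n$. We conclude
by~\eqref{eq:uw}.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

The previous lemmas show that the ratio of a scheme cannot be approximated, even
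when the ports are fixed. This step uses no complexity hypothesis.

\begin{proposition}\label{prop:gap}
From a Turing machine $M$, one can compute a finite set $\cT_M$ of tiles and a
rational $\varepsilon>0$ with the following property. For every integer $b\geq36$
and every rational $\gamma\in[0,1]$, the ratio $\rho$ of $\Sigma(\cT_M,b,\gamma)$
exists and satisfies
\[
37\rho=b+2\gamma\ \text{ if $M$ halts},\qquad
37\rho\leq b+2\gamma-\varepsilon/3\ \text{ otherwise}.
\]
\end{proposition}

\begin{proof}
We apply Theorem~\ref{thm:AL} to $M$ and Lemma~\ref{lem:tiles} to the resulting
test, and we set $\varepsilon=\lambda/(2\cdot5^\tau\Delta)$. By
Lemma~\ref{lem:count} and~\eqref{eq:uw}, the ratio exists and
$37\rho\leq b+2\gamma$.

If $M$ halts, there are boards with an arbitrarily small proportion $\zeta$ of
uncovered points. Lemma~\ref{lem:complete} gives
$37\rho\geq(b+2\gamma)/(1+2\zeta)$ for each of them, hence equality holds.

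If $M$ does not halt, every board has a proportion at least $\lambda/\Delta$ of
uncovered points, by the second item of Lemma~\ref{lem:tiles} and because
$\lambda/\Delta\leq1/2$. By Lemma~\ref{lem:repair}, every system then has
$\delta\geq\varepsilon n\geq\varepsilon(n+2z)/3$. Lemma~\ref{lem:count} gives
$u(I)\leq(b+2\gamma-\varepsilon/3)\,w(I)/37$.
\end{proof}

It remains to place the threshold of Corollary~\ref{cor:threshold} inside this gap.
We do not know $\sigma$, nor even that it is computable, so we let the supposed
classification find the threshold for us.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal{C}$ be the class $\IncP_a$, or the class $\DelayP$, in which case we
set $a=1$. Define
\[
b=\left\lfloor\frac{37a}{\sigma}\right\rfloor-1,\qquad
\theta=\frac12\left(\frac{37a}{\sigma}-b\right).
\]
Since $0<\sigma\leq1$, we have $b\geq36$ and $1/2\leq\theta<1$. The integer $b$ is
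now fixed, so all the languages
$\Gamma_{M,\gamma}=\Gamma(\Sigma(\cT_M,b,\gamma))$ have the same domain $D$. They
can be computed from $M$ and $\gamma$, and they satisfy the promise of the theorem.
By Corollary~\ref{cor:threshold}, the problem $\Enum(\Gamma_{M,\gamma})$ is in
$\mathcal{C}$ if $37\rho<b+2\theta$, and it is not if $37\rho>b+2\theta$.

Suppose that an algorithm decides, for each of these languages, whether its
enumeration problem is in $\mathcal{C}$. Fix a machine $M_0$ which halts. By
Proposition~\ref{prop:gap}, if the algorithm accepts $\Gamma_{M_0,\gamma}$ then
$\gamma\leq\theta$, and if it rejects then $\gamma\geq\theta$. By bisection of
$[0,1]$, we can thus compute arbitrarily short rational intervals which contain
$\theta$.

Now let $M$ be any machine, and compute $\varepsilon$ by
Proposition~\ref{prop:gap}. We bisect until the interval has length less than
$\varepsilon/12$ and its right end $\alpha$ is less than $1$, which happens because
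$\theta<1$. We choose a rational $\gamma$ with
$\alpha<\gamma<\min(1,\alpha+\varepsilon/12)$, so that
$\theta<\gamma<\theta+\varepsilon/6$. If $M$ halts, then
$37\rho=b+2\gamma>b+2\theta$ and the algorithm rejects $\Gamma_{M,\gamma}$. If $M$
does not halt, then $37\rho\leq b+2\gamma-\varepsilon/3<b+2\theta$ and it accepts.
We have decided the halting problem, a contradiction.
\end{proof}

The same proof applies to algorithms with polynomial delay \emph{and} polynomial
space. Indeed, Propositions~\ref{prop:upper} and~\ref{prop:lower} use only
polynomial space besides that of the algorithm they call. It is enough to replace
$\sigma$ by the exponent of $\CSAT$ in polynomial space, which lies between
$\sigma$ and $1$.

\section{An explicit domain}\label{sec:explicit}

The size of the domain in Theorem~\ref{thm:main} depends on $\sigma$. When
$\sigma=1$, exhaustive search attains the threshold exactly, and we no longer need
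a gap. We can then replace Theorem~\ref{thm:AL} by the following result.

\begin{theorem}[Bridson and Wilton~\cite{BW}]\label{thm:BW}
No algorithm decides, given a finite presentation of a group, whether this group
has a nontrivial finite quotient.
\end{theorem}

\begin{theorem}
Assume that $\sigma=1$. Over a domain with $(2^{77}+1)\,2^{111}$ elements, the set
of languages $\Gamma$ with $\Enum(\Gamma)\in\DelayP$ is not recursively enumerable.
\end{theorem}

\begin{proof}
Given a finite presentation with a nonempty set $S$ of generators, consider the
test in which a point is good when all relators fix it and some generator moves it.
An action without bad points yields a nontrivial finite quotient of the group.
Conversely, the regular action of such a quotient has no bad point.

Let $\cT$ be given by Lemma~\ref{lem:tiles}. We modify $\Sigma(\cT,37,0)$ by adding
one search port, which $\Dead$ sets to $0$ and which every other shape requires to
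be equal on all its arguments. The new scheme $\Sigma'$ has $76$ search ports and
$111$ padding ports, which gives the announced domain.

Suppose that the group has a nontrivial finite quotient. By Lemmas~\ref{lem:tiles}
and~\ref{lem:complete}, there is a system in which all variables are live, $z=0$,
and $u(I)\geq37n=w(I)$ before the new port is counted. This port adds at least $1$
to $u(I)$. Hence $u(I)>w(I)$, and since $\sigma=1$, Proposition~\ref{prop:lower}
shows that $\Enum(\Gamma(\Sigma'))\notin\DelayP$.

Suppose that the group has no such quotient. By Lemma~\ref{lem:tiles}, every board
has an uncovered point. By Lemma~\ref{lem:repair}, every system with a live
variable has $\delta\geq1$. On a connected system with a live variable, the new
port adds at most $1$ to $u(I)$, so Lemma~\ref{lem:count} gives
$u(I)\leq w(I)-\delta+1\leq w(I)$. Without live variables both dimensions are $0$.
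As $u$ and $w$ are additive over connected components, $u(I)\leq w(I)$ holds for
all systems. Proposition~\ref{prop:upper} with $c=a=1$ gives
$\Enum(\Gamma(\Sigma'))\in\DelayP$.

The presentations of groups with a nontrivial finite quotient can be enumerated, by
trying all maps from the generators to finite symmetric groups. By
Theorem~\ref{thm:BW}, the other presentations cannot, and the theorem follows.
\end{proof}

Thus, if $\sigma=1$, every effective list of sufficient conditions for polynomial
delay misses some tractable language.

We end with what our construction does not give. Its domains are very large, and it
leaves room for a classification on small ones.

\begin{openproblem}
Is polynomial delay decidable for the languages on three elements, which were
studied in~\cite{SS}?
\end{openproblem}

If $\sigma=0$, then all our languages have polynomial delay by
Corollary~\ref{cor:threshold}. A weaker hypothesis would therefore require
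different languages.

\begin{openproblem}
Does the undecidability of polynomial delay follow from
$\mathsf{P}\neq\mathsf{NP}$ alone?
\end{openproblem}

Finally, all our languages are in $\IncP$. Theorem~\ref{thm:main} applies to each
level $\IncP_a$, but it says nothing about their union.

\begin{openproblem}
Is the set of languages $\Gamma$ with $\Enum(\Gamma)\in\IncP$ decidable?
\end{openproblem}

\end{document}
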